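\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\mod{\operatorname{mod}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Nat}{\operatorname{Nat}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\tridim}{\operatorname{tri.dim}}
\newcommand{\Xtridim}[1]{#1\mbox{-}\tridim}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\D}{\mathsf{D}}
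\newcommand{\Db}{\mathsf{D}^{\mathrm b}}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lotimes}{\otimes^{\mathrm L}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\DD}{\mathbb D}
\newcommand{\Z}{\mathbb Z}

\begin{document}
\title[Homotopy finiteness over perfect fields]{Homotopy finiteness of derived categories\\ over perfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bounded derived category of coherent sheaves on a separated scheme of finite type over a perfect field is homotopically finitely presented.
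This conjecture of Kontsevich was known in characteristic zero, by way of resolution of singularities.
Our proof uses a thick subcategory of a category of functors, and it also applies to non-commutative coherent algebras.
For such algebras we construct smooth categorical compactifications in characteristic zero and, after a nilpotent thickening, in positive characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Homotopically finitely presented (\emph{hfp}) dg categories were singled out by To\"en and Vaqui\'e \cite{TV} in their construction of moduli stacks of objects.
They are the compact objects among dg categories up to Morita equivalence, and they play the role that finitely dominated spaces play in topology.
There are implications
\[
\text{smooth and proper}\ \Rightarrow\ \text{hfp}\ \Rightarrow\ \text{smooth}\ \Rightarrow\ \text{finite Rouquier dimension}.
\]

Let $X$ be a separated scheme of finite type over a perfect field.
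Rouquier \cite{R} proved that $\Db(\coh X)$ has finite dimension; see \cite{Ao} for a generalization.
Lunts \cite{L} proved that it is smooth, and Elagin, Lunts and Schn\"urer \cite{ELS} did the same for algebras finite over a finitely generated center.
Kontsevich conjectured that $\Db(\coh X)$ is hfp, and Efimov \cite{E1} confirmed this in characteristic zero.
The model for his argument is the localization
\begin{equation}\label{model}
\Db(\mod\End_\Lambda(M))\longrightarrow\Db(\mod\Lambda)
\end{equation}
for a finite dimensional algebra $\Lambda$, where $M$ is a generator whose endomorphism ring has finite global dimension \cite{Au}.
For schemes, the source of \eqref{model} is replaced by a categorical resolution of Kuznetsov and Lunts \cite{KL}, which is built from Hironaka's theorem.
A localization theorem for resolutions of threefolds in any characteristic was recently given by Shen and Sun \cite{SS}.
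To our knowledge, homotopy finiteness in positive characteristic has remained open.
Our first main result settles it, and covers non-commutative algebras as well.

\begin{theorem}\label{main}
Let $X$ be a separated scheme of finite type over a perfect field $k$, and let $\cA$ be an $\cO_X$-algebra which is coherent as an $\cO_X$-module.
Then $\Db(\coh\cA)$ is hfp over $k$.
In particular, so is $\Db(\coh X)$.
\end{theorem}

\noindent
The statement fails over every imperfect field, since a finite inseparable field extension is not smooth.

The proof uses neither resolution of singularities nor alterations.
It rests on a criterion that can be stated in the language of Aihara, Araya, Iyama, Takahashi and Yoshiwaki \cite{AAITY}, who measure a triangulated category $\cT$ against a whole subcategory $\cX$, by the dimension $\Xtridim{\cX}\cT$.
We take for $\cT$ a category of dg functors.

\begin{theorem}\label{intro criterion}
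Let $\cS$ be a smooth dg category, and let $\cF$ consist of the endofunctors of $\cS$ that factor through an hfp category.
Then $\cS$ is hfp if and only if
\[
\Xtridim{\cF}\Fun(\cS,\cS)<\infty.
\]
\end{theorem}

\noindent
Thus cones and direct summands of functors may be used freely, and this makes a noetherian induction possible.

Next we consider \emph{smooth compactifications}, that is, presentations of a dg category as the quotient of a smooth and proper one by a single object.
Efimov constructed one for $\Db(\coh X)$ in characteristic zero \cite{E1}, and showed that an hfp category need not have one \cite{E2}.
Theorem \ref{main}, combined with a relative form of his finiteness obstruction \cite{E3}, gives our second main result.

\begin{theorem}\label{main2}
Let $X$ and $\cA$ be as in Theorem \ref{main}.
\begin{enumerate}[{\rm(1)}]
\item If $k$ has characteristic zero, then $\Db(\coh\cA)$ has a smooth compactification.
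\item If $k$ has characteristic $p>0$, then $\Db(\coh\cA[t]/(t^n))$ has a smooth compactification for some power $n$ of $p$.
One can take $n=1$ if $\cA=\cO_X$ and $\dim X\le3$.
\item In any characteristic, $\Db(\coh\cA[t^{\pm1}])$ has a smooth compactification with a full exceptional collection.
\end{enumerate}
\end{theorem}

\noindent
For proper $X$, the first two assertions yield smooth and proper categorical resolutions (Corollary \ref{resolution}).
We do not know whether $n=1$ is always possible in (2).

Section \ref{prelim} collects the facts we need on dg categories and coherent algebras.
Section \ref{functors} proves Theorem \ref{intro criterion} and treats algebras that are not prime.
Section \ref{kernels} treats prime algebras and finishes the proof of Theorem \ref{main}.
Section \ref{applications} contains the applications, including Theorem \ref{main2}.

\section{Preliminaries}\label{prelim}

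We fix a perfect field $k$.
Schemes are separated and of finite type over $k$, modules are right modules, and subcategories are strictly full.

\begin{notation}
Let $\Cat$ be the $\infty$-category of small dg categories over $k$ up to Morita equivalence.
We represent its objects by pretriangulated idempotent complete dg categories, and call its morphisms \emph{functors}.
Equivalently, they are $k$-linear exact functors of idempotent complete stable $\infty$-categories.
We write $\cS(a,b)$ for Hom complexes and $\thick\cX$ for thick closures.
An object $G$ with $\thick G=\cS$ is a \emph{generator}.

There are a tensor product $\cS\otimes\cT$ and an internal Hom $\Fun(\cS,\cT)$ in $\Cat$ \cite{To}.
The mapping space $\Map(\cS,\cT)$ is the maximal subgroupoid of $\Fun(\cS,\cT)$.
The Hom complexes of $\Fun(\cS,\cT)$ are given by
\begin{equation}\label{nat}
\Nat(H,H')\simeq\RHom\bigl(\cS(-,-),\,\cT(H-,H'-)\bigr),
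\end{equation}
computed in the derived category of $\cS$-bimodules.
The perfect bimodules are the objects of $\cS^e=\cS^\op\otimes\cS$.
In a filtered colimit in $\Cat$, every object comes from some stage, and Hom complexes are the colimits of those at the stages.
\end{notation}

For a subcategory $\cX$ of a triangulated category $\cT$, let $\langle\cX\rangle_n$ consist of the objects built from $\cX$ by finite sums, summands, shifts and at most $n-1$ cones.

\begin{definition}
(1) Following \cite[Definition 2.2]{AAITY}, put
\[
\Xtridim{\cX}\cT=\inf\{n\ge0\mid\cT=\langle\cX\rangle_{n+1}\}.
\]
(2) A category $\cS\in\Cat$ is \emph{smooth} if the bimodule $\cS(-,-)$ is perfect; we then denote it by $\Delta_\cS\in\cS^e$.
It is \emph{proper} if its Hom complexes lie in $\Perf k$.
It is \emph{hfp} if $\Map(\cS,-)$ preserves filtered colimits.
\end{definition}

A \emph{finite cell} dg algebra is obtained from $k$ by finitely many steps $A\mapsto A\langle y\rangle$, where $y$ is a free variable and $dy$ is a cycle of $A$.
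We use the following results from \cite[Section 2]{TV}; see also \cite[Section 3]{AG}.

\begin{proposition}\label{TV}
\begin{enumerate}[{\rm(1)}]
\item A category is hfp if and only if it is equivalent to $\Perf A$ for a homotopy retract $A$ of a finite cell dg algebra.
In particular, an hfp category has a generator.
\item Smooth and proper categories are hfp, and hfp categories are smooth.
\item If $\cD$ is smooth and proper, then $\Fun(\cD,\cT)\simeq\cD^\op\otimes\cT$, naturally in $\cT$.
\end{enumerate}
\end{proposition}

For $E\in\cC$, let $\cC/E$ be the idempotent completion of the dg quotient of $\cC$ by $\thick E$.
We call $\cC\to\cC/E$ a \emph{finite localization}.
The following properties are standard \cite{D,Th}.
\begin{enumerate}[(L1)]
\item $\Fun(\cC/E,\cT)$ is the subcategory of $\Fun(\cC,\cT)$ of functors that kill $E$.
\item The essential image of $\cC\to\cC/E$ is a triangulated subcategory, which contains $M\oplus M[1]$ for every $M\in\cC/E$.
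\item Among categories with generators, finite localizations are closed under composition and tensor product.
\end{enumerate}
An object that vanishes in a filtered colimit vanishes at some stage.
So by (L1), a finite localization of an hfp category is hfp.

A \emph{coherent algebra} on $X$ is an associative unital $\cO_X$-algebra $\cA$ which is coherent as a module.
Its \emph{ideals} are understood to be coherent and two-sided.
Let $\D(\cA)$ be the derived category of quasi-coherent $\cA$-modules.
We identify $\Db(\cA):=\Db(\coh\cA)$ with its subcategory of complexes with bounded coherent cohomology.
If $G$ is a compact generator of $\D(\cO_X)$, then $G\Lotimes\cA$ is one of $\D(\cA)$ by adjunction, and we put $\Perf\cA=\thick(G\Lotimes\cA)$.
Such a $G$ exists, and $G\boxtimes G$ is a compact generator on $X\times X$ \cite[Theorem 3.1.1 and Lemma 3.4.1]{BV}.

By \cite[Theorem 3.2]{Mi}, a Serre quotient of abelian categories induces a Verdier quotient of bounded derived categories.
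Its kernel consists of the complexes with cohomology in the Serre subcategory.

\begin{lemma}\label{support}
Let $\cA$ be a coherent algebra on $X$.
Let $Z\subseteq X$ be closed, with ideal $\fa$ and complement $U$, and let $\Db_Z(\cA)$ consist of the complexes with cohomology supported on $Z$.
\begin{enumerate}[{\rm(1)}]
\item Restriction induces an equivalence $\Db(\cA)/\Db_Z(\cA)\simeq\Db(\cA|_U)$, and $\Db_Z(\cA)$ is the thick closure of $\coh(\cA/\fa\cA)$.
\item Every object of $\Db_Z(\cA)$ comes from $\Db(\cA/\fa^n\cA)$ for some $n$.
\item $\cA$ extends to a coherent algebra on a proper scheme containing $X$ as a dense open subscheme.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Restriction of coherent modules is a Serre quotient, and every module in its kernel is killed by a power of $\fa$.

(2) By the Artin--Rees lemma, essential extensions of $\fa$-torsion quasi-coherent modules are $\fa$-torsion.
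So the object has an injective resolution by torsion modules.
Truncate it, and pass to a quasi-isomorphic coherent subcomplex.

(3) Take a Nagata compactification $j:X\to\overline X$ and a coherent sheaf $M$ on $\overline X$ extending $\cA$.
Left multiplication embeds $\cA$ in $\sEnd_{\cO_X}(\cA)$.
The preimage of $j_*\cA$ under $\sEnd(M)\to j_*\sEnd_{\cO_X}(\cA)$ is the required algebra.
\end{proof}

We call $\cA$ \emph{prime} if it is nonzero and any product of two nonzero ideals is nonzero.

\begin{lemma}\label{prime}
If $\cA$ is prime, then there is an affine open $U\subseteq X$ such that $\cA(U)$ is a nonzero Azumaya algebra over a smooth commutative $k$-algebra.
\end{lemma}

\begin{proof}
Take an affine open $j:U\to X$ with $\Lambda=\cA(U)\ne0$, and let $\fa$ define its complement.
The kernel of $\cA\to j_*j^*\cA$ is killed by some $\fa^n\cA\ne0$, so it is zero.
Taking preimages of ideals, we see that $\Lambda$ is a prime ring.
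Its center $C$ is a domain, finite over the image $R$ of $\cO_X(U)$, and $\Lambda$ becomes central simple over the fraction field of $C$.
As $k$ is perfect, there is a nonzero $c\in C$ such that $C_c$ is smooth and $\Lambda_c$ is Azumaya over it.
Since $c$ divides a nonzero element of $R$, it remains to shrink $U$.
\end{proof}

The tensor product over $k$ of two such Azumaya algebras is again one, so it has finite global dimension.

Let $\delta:X\to X\times X$ be the diagonal, and put $\cA^e=\cA^\op\boxtimes\cA$.
A dualizing complex $\omega$ of $X$ gives an equivalence
\[
\DD=\mathrm R\sHom_{\cO_X}(-,\omega):\Db(\cA)^\op\to\Db(\cA^\op),
\]
since biduality can be checked on the underlying complexes of $\cO_X$-modules.
The last result of this section is known for schemes \cite{L} and for rings \cite{ELS}, and the proof follows those papers.

\begin{proposition}\label{smooth}
Let $\cA$ and $\cA'$ be coherent algebras on $X$ and $X'$.
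\begin{enumerate}[{\rm(1)}]
\item The functor $\boxtimes:\Db(\cA)\otimes\Db(\cA')\to\Db(\cA\boxtimes\cA')$ is an equivalence.
\item $\Db(\cA)$ is smooth.
Under the equivalence $\Db(\cA)^e\simeq\Db(\cA^e)$ given by $\DD$ and {\rm(1)}, its diagonal bimodule corresponds to $\delta_*\DD\cA$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Full faithfulness is the K\"unneth formula for $\RHom$.
Finite affine covers reduce it to the affine case, where it follows by taking bounded above resolutions by finite free modules.

The essential image $\cT$ is thus a thick subcategory.
We may assume that both algebras are nonzero.
By noetherian induction on their ideals, we may also assume that $\cT$ contains every coherent module killed by a nonzero ideal of $\cA$ or of $\cA'$.
If $IJ=0$ for nonzero ideals $I,J$ of one of the algebras, then every coherent module $M$ lies in $\cT$, because $MI$ and $M/MI$ do.

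Otherwise both algebras are prime.
Choose $U$ and $U'$ by Lemma \ref{prime}, and let $\fa$ and $\fa'$ define their complements.
A coherent module $M$ vanishing on $U\times U'$ is killed by some $\fa^n\fa'^n$.
It lies in $\cT$, because $M\fa^n$ and $M/M\fa^n$ do.
So $\cT$ contains the kernel of restriction to $U\times U'$.
The quotient by this kernel is generated by $\cA\boxtimes\cA'\in\cT$, since $\cA(U)\otimes_k\cA'(U')$ has finite global dimension.
Hence $\cT$ is the whole category.

(2) Let $L\in\Db(\cA^\op)$.
The right adjoint of $L\boxtimes-$ sends $K\in\Db(\cA^e)$ to $\mathrm Rp_{2*}\mathrm R\sHom_{p_1^*\cA^\op}(p_1^*L,K)$.
For $K=\delta_*\DD\cA$ this is $\mathrm R\sHom_{\cA^\op}(L,\DD\cA)\simeq\DD L$.
Therefore
\[
\RHom_{\cA^e}(\DD N\boxtimes M,\delta_*\DD\cA)\simeq\RHom_\cA(M,N),
\]
naturally in $M,N\in\Db(\cA)$.
By (1), the diagonal bimodule is represented by $\delta_*\DD\cA$.
\end{proof}

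\section{Functor categories}\label{functors}

Two kinds of functor categories appear in this section.
Categories of dg functors give our criterion for homotopy finiteness.
Modules over the endomorphism algebra of a generator, as in \cite[Section 3]{AAITY}, then allow us to apply it to algebras that are not prime.

\begin{definition}
For $\cS,\cT\in\Cat$, let $\cF(\cS,\cT)$ be the subcategory of $\Fun(\cS,\cT)$ of functors isomorphic to a composite $\cS\to\cC\to\cT$ with $\cC$ hfp.
We write $\cF$ when $\cS$ and $\cT$ are clear.
\end{definition}

The following result contains Theorem \ref{intro criterion}.

\begin{theorem}\label{criterion}
The following are equivalent for a smooth category $\cS$.
\begin{enumerate}[{\rm(1)}]
\item $\cS$ is hfp.
\item $\Xtridim{\cF}\Fun(\cS,\cS)<\infty$.
\item $\id_\cS$ belongs to $\thick\cF(\cS,\cS)$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (1) holds, then the dimension in (2) is zero.
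Clearly (2) implies (3).

Assume (3).
For any $H:\cS\to\cT$, composition with $H$ is exact, and it sends $\cF(\cS,\cS)$ into $\cF(\cS,\cT)$ and $\id_\cS$ to $H$.
Hence
\begin{equation}\label{generate}
\Fun(\cS,\cT)=\thick\cF(\cS,\cT)\quad\text{for every }\cT.
\end{equation}
Let $\cT=\varinjlim\cT_i$ be a filtered colimit, and consider
\[
\Theta:\varinjlim\Fun(\cS,\cT_i)\longrightarrow\Fun(\cS,\cT).
\]

(i) The functor $\Theta$ is fully faithful.
Indeed, take $H_i,H_i':\cS\to\cT_i$.
Write $H_j,H_j'$ and $H,H'$ for the induced functors to $\cT_j$ and $\cT$.
The bimodule $\cT(H-,H'-)$ is the filtered colimit of the bimodules $\cT_j(H_j-,H_j'-)$.
Since $\cS(-,-)$ is perfect, \eqref{nat} gives $\varinjlim\Nat(H_j,H_j')\simeq\Nat(H,H')$.

(ii) The functor $\Theta$ is essentially surjective.
Indeed, its source is idempotent complete, so its essential image is thick by (i).
A functor from an hfp category to $\cT$ factors through some $\cT_i$.
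Thus the essential image contains $\cF(\cS,\cT)$, and \eqref{generate} applies.

Passing to maximal subgroupoids, we get $\varinjlim\Map(\cS,\cT_i)\simeq\Map(\cS,\cT)$.
\end{proof}

Endomorphism algebras like the one in the next proof go back to Auslander \cite{Au}.
They are used for non-reduced schemes in \cite{KL,E1}.

\begin{proposition}\label{nonprime}
Let $\cA$ be a nonzero coherent algebra which is not prime.
If $\Db(\cA/I)$ is hfp for every nonzero ideal $I$, then $\Db(\cA)$ is hfp.
\end{proposition}

\begin{proof}
Choose a nonzero ideal $J$ whose left annihilator $I=\{a\mid aJ=0\}$ is nonzero.
Then $I$ is an ideal, and we have a coherent algebra
\[
\Gamma=\sEnd_\cA(\cA\oplus\cA/J)=\begin{pmatrix}\cA&I\\ \cA/J&\cA/J\end{pmatrix}.
\]
Let $e_1,e_2$ be the diagonal idempotents.
Then $\Gamma/\Gamma e_2\Gamma=\cA/I$ and $\Gamma/\Gamma e_1\Gamma=\cA/(I+J)$.

(i) We show that $\Db(\Gamma)$ is hfp.
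As a left module over $e_2\Gamma e_2=\cA/J$, the sheaf $e_2\Gamma$ is free on $e_2$ and the projection $\pi:\cA\to\cA/J$.
Since $\pi$ is surjective, right multiplication by $\pi$ is injective on $\Gamma e_2$.
Hence multiplication gives an exact sequence of $\Gamma$-bimodules
\[
0\to\Gamma e_2\otimes_{\cA/J}e_2\Gamma\to\Gamma\to\cA/I\to0,
\]
whose first term is $(\Gamma e_2)^{\oplus2}$ as a left module.
So $\cA/I$ has flat dimension at most one as a left $\Gamma$-module.
We obtain a triangle of endofunctors of $\Db(\Gamma)$,
\[
(-)e_2\otimes_{\cA/J}e_2\Gamma\longrightarrow\id\longrightarrow-\Lotimes_\Gamma\cA/I.
\]
Its outer terms factor through $\Db(\cA/J)$ and $\Db(\cA/I)$ respectively, so they lie in $\cF$.
Proposition \ref{smooth} and Theorem \ref{criterion} show that $\Db(\Gamma)$ is hfp.

(ii) The functor $(-)e_1:\coh\Gamma\to\coh\cA$ is exact, and its right adjoint $\sHom_\cA(\cA\oplus\cA/J,-)$ is fully faithful.
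This is the sheaf version of the adjoint pair in \cite[Theorem 3.4]{AAITY}.
Thus $(-)e_1$ is a Serre quotient with kernel $\coh(\cA/(I+J))$, and $\Db(\Gamma)\to\Db(\cA)$ is a Verdier quotient.
Its kernel is generated by the image of a generator of the hfp category $\Db(\cA/(I+J))$.
So $\Db(\cA)$ is a finite localization of $\Db(\Gamma)$, and it is hfp.
\end{proof}

\section{Generically perfect kernels}\label{kernels}

For a prime algebra, the diagonal is a perfect bimodule over a nonempty open set.
In this section we use this to build the identity functor out of functors that factor through $\Perf k$ or through a proper quotient of the algebra.

The lemma below is a global form of a familiar argument with Koszul complexes; compare \cite{O,IT}.
It will be important that the term supported on $W$ is the tensor product of $K$ with a perfect complex.

\begin{lemma}\label{koszul}
Let $\cB$ be a coherent algebra on $Y$, and let $j:V\to Y$ be an open subscheme with complement $W$.
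Let $K\in\Db(\cB)$ be such that $K|_V$ is perfect.
Then there is a triangle
\[
K\Lotimes_{\cO_Y}Q\to K'\to P
\]
where $K$ is a direct summand of $K'$, the complex $Q\in\Perf\cO_Y$ is supported on $W$, and $P\in\Perf\cB$.
\end{lemma}

\begin{proof}
In this proof, $\otimes$ means $\Lotimes_{\cO_Y}$.
The object $K$ is a filtered colimit of perfect objects in $\D(\cB)$, and $K|_V$ is compact.
So there is a triangle $P_0\to K\xrightarrow{g}N$ with $P_0\in\Perf\cB$ and $g|_V=0$.
By Lemma \ref{support}(1), the morphism $g$ factors through some $T\in\Db_W(\cB)$.

The complexes in $\D(\cO_Y)$ supported on $W$ form a category that is compactly generated by its perfect complexes \cite[Theorem 6.8]{R}.
Hence $\mathrm R\Gamma_W\cO_Y$ is a filtered colimit of perfect complexes $Q_\alpha$ supported on $W$.
Let $C_\alpha$ be the cone of $Q_\alpha\to\cO_Y$.
Then $\varinjlim C_\alpha=\mathrm Rj_*\cO_V$.

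Let $i:W\to Y$ be the reduced closed subscheme, with ideal $\fa$.
The objects $\mathrm Li^*C_\alpha$ are compact and have colimit zero.
So each of them maps to zero at a later stage.
For $S\in\coh(\cB/\fa\cB)$ we have $S\otimes C_\alpha\simeq S\Lotimes_{\cO_W}\mathrm Li^*C_\alpha$, and therefore the ind-object $(S\otimes C_\alpha)_\alpha$ of $\Db(\cB)$ is zero.
The assignment $S\mapsto(S\otimes C_\alpha)_\alpha$ is an exact functor to $\operatorname{Ind}\Db(\cB)$.
By Lemma \ref{support}(1) it vanishes on all of $\Db_W(\cB)$.

In particular, $T\to T\otimes C_\alpha$ is zero for some $\alpha$.
Put $Q=Q_\alpha$ and $C=C_\alpha$.
The composite $K\to K\otimes C\to N\otimes C$ factors through $T\to T\otimes C$, so it vanishes.
Hence $K\to K\otimes C$ lifts to the perfect object $P=P_0\otimes C$.
Let $K'$ be the homotopy pullback of $K\to K\otimes C\leftarrow P$.
The lift gives a section of $K'\to K$, and the fiber of $K'\to P$ is $K\otimes Q$.
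\end{proof}

\begin{proposition}\label{primecase}
Let $\cA$ be a prime coherent algebra on a proper scheme $X$.
If $\Db(\cA/I)$ is hfp for every nonzero ideal $I$, then $\Db(\cA)$ is hfp.
\end{proposition}

\begin{proof}
Put $\cS=\Db(\cA)$.
For a coherent algebra $\cA'$ on $X$ and $L\in\Db(\cA^\op\boxtimes\cA')$, consider the functor
\[
\Phi_L=\mathrm Rp_{2*}\bigl(p_1^*(-)\Lotimes_{p_1^*\cA}L\bigr):\D(\cA)\to\D(\cA').
\]
The objects $L\in\Db(\cA^e)$ with $\Phi_L(\cS)\subseteq\cS$ form a thick subcategory.
On it, $L\mapsto\Phi_L$ is an exact functor to $\Fun(\cS,\cS)$.
Let $\cX\subseteq\Db(\cA^e)$ be the preimage of $\thick\cF$, which is again thick.
The kernel $K=\delta_*\cA$ gives the identity functor.
By Proposition \ref{smooth} and Theorem \ref{criterion}, it suffices to prove that $K\in\cX$.

Choose $U$ by Lemma \ref{prime}, and let $Z$ be its complement, with ideal $\fa$.
Then $K$ is perfect on $U\times U$.
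Take $P$ and $Q$ as in Lemma \ref{koszul} for $\cB=\cA^e$ and $V=U\times U$.
We show that $P$ and $L=K\Lotimes Q$ lie in $\cX$.

(i) Let $G$ be a compact generator of $\D(\cO_X)$.
Then $\Perf\cA^e$ is generated by $(G\Lotimes\cA)\boxtimes(G\Lotimes\cA)$.
This kernel gives the functor
\[
M\longmapsto\mathrm R\Gamma(X,M\Lotimes G)\otimes_k(G\Lotimes\cA).
\]
As $X$ is proper, its restriction to $\cS$ is a composite $\cS\to\Perf k\to\cS$.
Hence $\Perf\cA^e\subseteq\cX$, and $P\in\cX$.

(ii) By the projection formula, $L\simeq\delta_*(\cA\Lotimes\mathrm L\delta^*Q)$.
So $\Phi_L$ is the tensor product with the perfect complex $\mathrm L\delta^*Q$, and it preserves $\cS$.
Moreover, $L$ is supported on $\delta(Z)\subseteq X\times Z$.
By Lemma \ref{support}(2), it comes from some $L'\in\Db(\cA^\op\boxtimes\cA/\fa^n\cA)$.
Then $\Phi_L$ is $\Phi_{L'}$ followed by restriction of scalars.
A complex has bounded coherent cohomology if its restriction of scalars does.
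Therefore $\Phi_L$ is a composite
\[
\cS\xrightarrow{\Phi_{L'}}\Db(\cA/\fa^n\cA)\longrightarrow\cS.
\]
The ideal $\fa^n\cA$ is nonzero on $U$, so the middle category is hfp.
Thus $L\in\cX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $X$ is proper.
By noetherian induction, we may assume that $\Db(\cA/I)$ is hfp for every nonzero ideal $I$.
The case $\cA=0$ is trivial, and the other cases are Propositions \ref{nonprime} and \ref{primecase}.

In general, extend $\cA$ to $\overline\cA$ on a proper scheme $\overline X$ by Lemma \ref{support}(3), and let $\fa$ define $\overline X\setminus X$.
By the proper case, $\Db(\overline\cA)$ is hfp and $\Db(\overline\cA/\fa\overline\cA)$ has a generator.
Lemma \ref{support}(1) shows that $\Db(\overline\cA)\to\Db(\cA)$ is a finite localization.
\end{proof}

\section{Applications}\label{applications}

We first record some special cases of Theorem \ref{main}, and then turn to compactifications and resolutions.

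\subsection{Algebras, singularity categories and group actions}

\begin{corollary}
The following categories are hfp over $k$.
\begin{enumerate}[{\rm(1)}]
\item $\Db(\mod\Lambda)$, for a module-finite algebra $\Lambda$ over a finitely generated commutative $k$-algebra.
\item The idempotent completion of the singularity category $\Db(\cA)/\Perf\cA$, for a coherent algebra $\cA$.
\item $\Db(\coh^GX)$, for a finite group $G$ of any order acting on a quasi-projective scheme $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertion (1) is the affine case of Theorem \ref{main}, and (2) follows because $\Perf\cA$ has a generator.
For (3), apply the theorem to the skew group algebra on $X/G$.
\end{proof}

\subsection{An obstruction to compactification}

A \emph{smooth compactification} of $\cS$ is a finite localization $q:\cC\to\cS$ with $\cC$ smooth and proper.
We call $\cS$ \emph{compactifiable} if it has one.
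Efimov \cite{E3} showed that the class of the diagonal in $K_0$ decides whether an hfp category has a finite cell model.
This subsection follows his idea, with cells indexed by arbitrary smooth and proper categories.
We give proofs because we need this relative form.

A functor $F:\cD\to\cS$ \emph{lifts} along $q$ if $F\simeq q\widetilde F$ for some $\widetilde F:\cD\to\cC$.
Let $\cD$ be smooth and proper.
By Proposition \ref{TV}(3), (L2) and (L3), we have:
\begin{itemize}
\item[$(*)$] The functors that lift along $q$ form a triangulated subcategory of $\Fun(\cD,\cS)$, which contains $F\oplus F[1]$ for every $F$.
\end{itemize}

For $N:\cD\to\cS$, let $\operatorname{Gl}(N)$ be the gluing of $\cD$ and $\cS$ along the bimodule $\cS(N-,-)$.
It is represented by the upper triangular dg category which is the tensor algebra of this bimodule.
By Yoneda's lemma, $\Map(\operatorname{Gl}(N),\cT)$ is therefore the space of triples
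\[
(G:\cS\to\cT,\quad H:\cD\to\cT,\quad H\to GN).
\]
If $\cS$ is also smooth and proper, then so is $\operatorname{Gl}(N)$ \cite[Theorem 3.24]{LS}.

Let $x:F_0\to F_1$ be a morphism in $\Fun(\cD,\cS)$ with fiber $N$.
Define $\cS\langle x\rangle$ to be the quotient of $\operatorname{Gl}(N)$ by the cone of the universal composite $H\to GN\to GF_0$, evaluated at a generator of $\cD$.
A functor out of $\cS\langle x\rangle$ is a functor $G$ together with a section of $GN\to GF_0$.
In other words,
\begin{equation}\label{cell}
\Map(\cS\langle x\rangle,\cT)\simeq\{(G:\cS\to\cT,\ \text{a null-homotopy of }Gx)\}.
\end{equation}
When $x=0$, the second datum is a morphism $GF_0\to GF_1[-1]$.

\begin{lemma}\label{attach}
Let $\cS$ be compactifiable, and let $\cD$ be smooth and proper.
\begin{enumerate}[{\rm(1)}]
\item Every functor $F:\cD\to\cS$ lifts along some smooth compactification of $\cS$.
\item $\cS\langle x\rangle$ is compactifiable for every morphism $x$ in $\Fun(\cD,\cS)$.
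\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that the fiber $N$ of $x:F_0\to F_1$ has a lift $\widetilde N$ along a smooth compactification $\cC\to\cC/E=\cS$.
Comparing universal properties, we get $\operatorname{Gl}(N)\simeq\operatorname{Gl}(\widetilde N)/E$.
So $\operatorname{Gl}(\widetilde N)\to\cS\langle x\rangle$ is a smooth compactification.
The composite of $F_0$ with $\cS\to\cS\langle x\rangle$ lifts along it, to the inclusion of $\cD$.

(ii) We prove (1).
Let $x:F\to F[2]$ be zero.
Its fiber $F\oplus F[1]$ lifts by $(*)$.
By (i), the category $\cS'=\cS\langle x\rangle$ has a smooth compactification along which the induced functor $F':\cD\to\cS'$ lifts.
Let $y:F'\to F'[1]$ be the universal morphism.
Its fiber lifts by $(*)$.
By (i) again, $\cS'\langle y\rangle$ has a smooth compactification along which the functor induced by $F$ lifts.
Finally, the pairs consisting of a morphism and a null-homotopy of it form a contractible space.
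So $\cS\to\cS'\langle y\rangle$ is an equivalence by \eqref{cell}.

(iii) To prove (2), apply (1) to the fiber of $x$ and use (i).
\end{proof}

Put $\cS[t^{\pm1}]=\cS\otimes\Perf k[t^{\pm1}]$.
A functor out of it is a functor out of $\cS$ together with an automorphism.
The proof of (2) below is Mather's mapping torus argument \cite{Ma}.

\begin{lemma}\label{torus}
Let $\cS$ be hfp.
\begin{enumerate}[{\rm(1)}]
\item There are functors $\cS\xrightarrow{s}\cR\xrightarrow{r}\cS$ with $rs\simeq\id$ and $\cR$ compactifiable.
\item $\cS[t^{\pm1}]$ has a smooth compactification with a full exceptional collection.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A functor from $\Perf A$ to $\cT$ is an object $T$ with a morphism of dg algebras $A\to\cT(T,T)$.
Hence \eqref{cell}, with $\cD=\Perf k$, gives $\Perf(A\langle y\rangle)\simeq(\Perf A)\langle dy\rangle$.
By Lemma \ref{attach}, the perfect derived category of a finite cell algebra is compactifiable.
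Now use Proposition \ref{TV}(1).

(2) Let $q:\cC\to\cR$ be the compactification just constructed.
Apply Lemma \ref{attach}(2) to the zero morphism $srq\to q[1]$, and then invert the universal morphism by a finite localization.
We obtain a compactifiable category $\cR'$.
By \eqref{cell} and (L1), the space $\Map(\cR',\cT)$ consists of the pairs $(G:\cR\to\cT,\ Gsr\simeq G)$.

Consider the space of quadruples
\[
(G:\cR\to\cT,\quad H:\cS\to\cT,\quad Gs\simeq H,\quad Hr\simeq G).
\]
Eliminating $H$ identifies it with $\Map(\cR',\cT)$.
Eliminating $G$ identifies it with $\Map(\cS[t^{\pm1}],\cT)$.
Thus $\cR'\simeq\cS[t^{\pm1}]$.
Every smooth and proper category used here is an iterated gluing of copies of $\Perf k$, so it has a full exceptional collection.
\end{proof}

\begin{definition}
Let $\cE(\cS,\cS')\subseteq\cS\otimes\cS'$ be the union of the essential images of the functors $F\otimes F'$, where $F:\cD\to\cS$ and $F':\cD'\to\cS'$ have smooth and proper sources.
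\end{definition}

Finite products in $\Cat$ are also coproducts.
So any finitely many objects of $\cE(\cS,\cS')$ come from a single pair $(F,F')$.

\begin{proposition}\label{wall}
Let $\cS$ and $\cS'$ be hfp.
\begin{enumerate}[{\rm(1)}]
\item $\cE=\cE(\cS,\cS')$ is a triangulated subcategory.
An object of $\cS\otimes\cS'$ lies in $\cE$ if and only if its class lies in the image of $K_0(\cE)$.
\item If $\Delta_\cS\in\cE(\cS^\op,\cS)$, then $\cS$ is compactifiable.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $M$ be the cone of a morphism between two objects in the image of $F\otimes F'$.
Choose $s,r$ for $\cS$ and $s',r'$ for $\cS'$ by Lemma \ref{torus}(1).
By Lemma \ref{attach}(1), the functors $sF$ and $s'F'$ lift along smooth compactifications $q$ and $q'$.
By (L2) and (L3), the object $(s\otimes s')M$ lies in the image of $q\otimes q'$.
Hence $M$ lies in the image of $rq\otimes r'q'$, and $\cE$ is triangulated.

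Since $\cE$ contains all objects $a\otimes a'$, every object is a summand of an object of $\cE$.
For triangulated subcategories with this property, the second assertion is Thomason's theorem \cite[Theorem 2.1]{Th}.

(2) We can write $\Delta_\cS\simeq(F^\op\otimes F)(M)$, where $F:\cD\to\cS$ has smooth and proper source and $M\in\cD^e$.
By Proposition \ref{TV}(3), the bimodule $M$ is $\cD(-,\phi-)$ for an endofunctor $\phi$ of $\cD$.
For $H:\cS\to\cT$, formula \eqref{nat}, adjunction and Yoneda's lemma give
\[
\Nat(H,H)\simeq\RHom\bigl(M,\cT(HF-,HF-)\bigr)\simeq\Nat(HF\phi,HF).
\]
These equivalences are compatible with functors out of $\cT$.

Take for $H$ the canonical functor $\cS\to\cS[t^{\pm1}]$, and let $x$ correspond to $t-1$.
Then $\cS[t^{\pm1}]\langle x\rangle$ is compactifiable by Lemmas \ref{torus}(2) and \ref{attach}(2).
A functor out of it consists of a functor out of $\cS$, an automorphism $\theta$ of that functor, and a homotopy from $\theta$ to the identity.
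The last two data form a contractible space.
Therefore $\cS[t^{\pm1}]\langle x\rangle\simeq\cS$.
\end{proof}

\subsection{Compactifications and resolutions of coherent algebras}

Let $p$ be the characteristic of $k$ if this is positive, and put $p=1$ otherwise.
Let $Y$ be an integral proper scheme, and consider the generically finite surjections onto $Y$ from smooth proper varieties.
In characteristic zero there is one of degree one \cite{H}.
In positive characteristic, for each prime $\ell\ne p$ there is one of degree prime to $\ell$, by Gabber's theorem \cite[Expos\'e X, Theorem 2.1]{ILO}.
Induction on the dimension of supports now gives:
\begin{itemize}
\item[$(**)$] For any proper scheme $Y$, the $\Z[1/p]$-module $K_0(\coh Y)[1/p]$ is spanned by the classes $[\mathrm R\pi_*\cO_{Y'}]$, where $\pi:Y'\to Y$ has smooth and proper source.
\end{itemize}
Varieties of dimension at most three have resolutions \cite{CP}.
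So if $\dim Y\le3$, then $(**)$ holds without inverting $p$.

\begin{proposition}\label{torsion}
Let $\cA$ and $\cA'$ be coherent algebras on proper schemes $X$ and $X'$.
Put $\cB=\cA\boxtimes\cA'$, and regard $\cE=\cE(\Db(\cA),\Db(\cA'))$ as a subcategory of $\Db(\cB)$.
Then $K_0(\cE)[1/p]\to K_0(\coh\cB)[1/p]$ is surjective.
\end{proposition}

\begin{proof}
Let $\xi\in X\times X'$ be a point with residue field $K$ and reduced closure $V$.
Let $L$ be a simple module over the fiber $\cA_K\otimes_K\cA'_K$ of $\cB$.
We look for a $\Z[1/p]$-linear combination of objects of $\cE$ supported on $V$ whose stalks at $\xi$ have total class $[L]$, in the Grothendieck group of $\cB_\xi$-modules of finite length with $p$ inverted.
This suffices, by the localization sequence for $K_0$ and induction on the dimension of supports.

(i) We write $L$ as a tensor product on a Severi--Brauer variety.
Let $B$ be the simple quotient of $\cA_K\otimes_K\cA'_K$ acting on $L$, and let $K'$ be its center.
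Let $A\subseteq B$ be the $K'$-subalgebra generated by the image of $\cA_K$.
It commutes with the image of $\cA'_K$, and together they generate $B$.
Hence the center of $A$ is $K'$, and the radical of $A$ generates a nilpotent ideal of $B$.
So $A$ is central simple over $K'$.

Let $S$ be the Severi--Brauer variety of $A$.
It carries a vector bundle $M_S$ with $A^\op\otimes_{K'}\cO_S\simeq\sEnd(M_S)$.
By Morita theory,
\[
L\otimes_{K'}\cO_S\simeq M_S\otimes N_S,\qquad N_S=\sHom_{A\otimes\cO_S}(M_S,L\otimes_{K'}\cO_S),
\]
where $N_S$ is a vector bundle with an action of $\cA'_K$.
Taking the closure of $S$ in a projective space over $V$, we obtain a proper morphism $(f,f'):Y\to V\subseteq X\times X'$ with generic fiber $S$.
Extend $M_S$ and $N_S$ to coherent modules $M$ and $N$ over $f^*\cA$ and $f'^*\cA'$.

(ii) Let $\pi:Y'\to Y$ have smooth and proper source.
Then $\Perf\cO_{Y'}$ is smooth and proper, and we have functors
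\[
F=\mathrm R(f\pi)_*(\pi^*M\Lotimes-),\qquad F'=\mathrm R(f'\pi)_*(\pi^*N\Lotimes-)
\]
from it to $\Db(\cA)$ and $\Db(\cA')$.
Here $\pi^*$ is the underived pullback.
Applying $F\otimes F'$ to the structure sheaf $\cO_\Delta$ of the diagonal of $Y'$, we get an object
\[
\mathrm R(f\pi\times f'\pi)_*\bigl((\pi^*M\boxtimes\pi^*N)\Lotimes\cO_\Delta\bigr)
\]
of $\cE$ supported on $V$.
Since $M$ and $N$ are locally free along $S$, its stalk at $\xi$ is $L\otimes_{K'}\mathrm R\Gamma(S,(\mathrm R\pi_*\cO_{Y'})|_S)$.

Define $\chi:K_0(\coh Y)\to\Z$ by taking the Euler characteristic over $K'$ of the restriction to $S$.
The stalk above has class $\chi(\mathrm R\pi_*\cO_{Y'})\cdot[L]$.
As $\chi(\cO_Y)=1$, the required combination exists by $(**)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Assertion (3) follows from Theorem \ref{main}, Lemma \ref{torus}(2) and Proposition \ref{smooth}(1).

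For (1) and (2) we may assume that $X$ is proper, by (L3) and the last paragraph of the proof of Theorem \ref{main}.
By Proposition \ref{torsion}, there is a power $n$ of $p$ such that $n[\delta_*\DD\cA]$ comes from $K_0(\cE)$.
In characteristic zero we have $n=1$.
If $\cA=\cO_X$ and $\dim X\le3$, then $[\delta_*\DD\cA]$ is an integral combination of the classes of the objects $\delta_*\mathrm R\pi_*\cO_{Y'}=\mathrm R(\pi\times\pi)_*\cO_\Delta$.
These lie in $\cE$, so again we can take $n=1$.

Put $\cA_n=\cA[t]/(t^n)$.
Restriction of scalars $\Db(\cA^e)\to\Db(\cA_n^e)$ is a tensor product of two functors, so it respects the subcategories $\cE$.
The bimodule $\cA_n$ has a filtration with $n$ factors isomorphic to $\cA$.
Hence $[\delta_*\DD\cA_n]$ is the image of $n[\delta_*\DD\cA]$.
The category $\Db(\cA_n)$ is hfp by Theorem \ref{main}.
Its diagonal lies in $\cE$ by Propositions \ref{smooth}(2) and \ref{wall}(1).
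So it is compactifiable by Proposition \ref{wall}(2).
\end{proof}

We finish with an extension of the theorem of Kuznetsov and Lunts \cite{KL} on proper schemes in characteristic zero.

\begin{corollary}\label{resolution}
Let $\cA$ be a coherent algebra on a proper scheme.
Put $\cB=\cA$ in characteristic zero, and otherwise $\cB=\cA[t]/(t^n)$ with $n$ as in Theorem \ref{main2}{\rm(2)}.
Then there are a smooth and proper category $\cC$, a finite localization $q:\cC\to\Db(\cB)$ and a fully faithful functor $q^*:\Perf\cB\to\cC$ such that
\[
\cC(q^*P,C)\simeq\RHom_\cB(P,qC)
\]
naturally in $P\in\Perf\cB$ and $C\in\cC$.
\end{corollary}

\begin{proof}
Take a smooth compactification $q$.
As the scheme is proper, $\RHom_\cB(P,-)$ sends $\Db(\cB)$ to $\Perf k$ for every perfect $P$.
We obtain functors
\[
(\Perf\cB)^\op\to\Fun(\Db(\cB),\Perf k)\to\Fun(\cC,\Perf k)\simeq\cC^\op.
\]
The first is fully faithful by Yoneda's lemma and the second by (L1).
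The equivalence is Proposition \ref{TV}(3).
The opposite of the composite is the required functor $q^*$.
\end{proof}

\end{document}
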